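\documentclass{article}
\usepackage{amsmath,amssymb,enumerate}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newenvironment{proof}{\noindent{\em Proof:} }{\hfill q.e.d.\medskip}
\newcommand{\ph}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\Y}{{\mathcal Y}}
\newcommand{\Sing}{{\mathcal S}}
\newcommand{\Ex}{{\mathbb E}}
\newcommand{\Prob}{{\mathbb P}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Logarithmic corrections to the diffusion coefficient\\ of the periodic Lorentz gas}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We add one impurity of radius $\delta$ to each cell of a planar periodic Lorentz gas with finite horizon. We prove that the diffusion coefficient can fail to be Lipschitz at $\delta=0$, with the exact law
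$D_\delta/D_0=1-(4+o(1))\,\delta\log(1/\delta)/(\lambda|Q|)$,
where $\lambda$ is the Lyapunov exponent and $|Q|$ is the free area of a cell. For a hard disk the law holds at every centre of symmetry, for instance in the classical triangular Lorentz gas. For a truncated Coulomb potential it holds in every such Lorentz gas, at all positions outside a set of Hausdorff dimension at most one. Outside the same set a hard disk produces linear response. Keller, Howard and Klages asked whether the logarithmic corrections of expanding maps also occur in physical systems. Our results show that they do.
\end{abstract}

\section{Introduction}

The diffusion coefficient of a deterministic random walk can depend very irregularly on a control parameter. Klages and Dorfman discovered this for piecewise linear maps of the line \cite{KD}. Keller, Howard and Klages \cite{KHK} identified the irregularity as a logarithmic correction to Lipschitz continuity. For piecewise expanding maps they proved that a parameter change of size $\delta$ moves the diffusion coefficient by $O(\delta\log^2\delta)$, and for certain piecewise linear maps they found increments of exact order $\delta\log\delta$. For averages of observables in unimodal families, the typical size of such increments was later determined by de Lima and Smania \cite{dLS}.

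These maps are meant as models for transport in mechanical systems. Simulations of the periodic Lorentz gas \cite{KDe} and of related billiards \cite{HKG} do show a fine structure in the diffusion coefficient, but they cannot reliably detect a logarithm. The paper \cite{KHK} ends with the problem of deciding whether logarithmic corrections occur in such physical systems. It suggests that the answer is tied to changes of the topological conjugacy class.

The rigorous results for billiards that we know of bound the irregularity from above. Chernov and Dolgopyat \cite[Chapter 5]{CD} proved that a Green--Kubo matrix of a dispersing billiard is log-Lipschitz in the position of a scatterer. Demers and Zhang \cite{DZ} obtained H\"older continuity of variances under a wide class of perturbations. Canestrari \cite{Can} recently proved linear response for the conditionally invariant measure when a small hole is opened. We are not aware of any particle system of this kind in which a logarithmic correction has been shown to be present.

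The goal of this paper is to exhibit such corrections and to compute them. We insert an impurity of radius $\delta$ into each cell of a Lorentz gas and find
\begin{equation}\label{eq:law}
  D_\delta=D_0\left(1-\frac{4+o(1)}{\lambda|Q|}\;\delta\log\frac1\delta\right)
  \qquad(\delta\to0).
\end{equation}
For a hard disk this holds at centres of symmetry. For a truncated Coulomb potential no symmetry is needed. The logarithm is the time $\lambda^{-1}\log(1/\delta)$ during which two rays at distance $\delta$ stay together. It is a classical counterpart of the Ehrenfest time in the theory of weak localization of Aleiner and Larkin \cite{AL}.

Section~\ref{sec:general} describes the model and states the results. Section~\ref{sec:mixing} proves mixing estimates that are uniform in $\delta$. In Section~\ref{sec:transport} we derive a first order formula for $D_\delta$ and evaluate it.

\section{The general setting}\label{sec:general}

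\subsection{The model and the main results}

Consider a locally finite, lattice periodic family of disjoint compact convex scatterers in the plane, with $C^3$ boundaries of positive curvature $\kappa$. We assume finite horizon: every straight line meets the interior of a scatterer. Let $Q$ be the billiard table on the torus and $|Q|$ its area. The particle has unit mass and unit speed, and $\lambda$ is the positive Lyapunov exponent of the flow.

Let $M$ be the collision space with the usual coordinates $(r,\ph)$, and let $F:M\to M$ be the billiard map. It preserves $dm=\cos\ph\,dr\,d\ph$, and we put $\mu=m/m(M)$. The mean free time is $\bar\tau=2\pi|Q|/m(M)$, and the Lyapunov exponent of $F$ is $\chi=\lambda\bar\tau$.

Fix a unit vector $e$ and label each scatterer in the plane by the $e$-coordinate of its centroid. Let $\psi:M\to\mathbb R$ be the increment of the label during one flight. It has mean zero by reversibility. The diffusion coefficient in direction $e$ is
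\begin{equation}\label{eq:D0}
  D_0=\frac{\sigma^2}{2\bar\tau},\qquad
  \sigma^2=\sum_{n\in\mathbb Z}\int\psi\cdot\psi\circ F^n\,d\mu .
\end{equation}
It is positive, and $t^{-1/2}e\cdot(q_t-q_0)$ converges in law to $\mathcal N(0,2D_0)$ \cite{BSC,CM}. Note that $\sigma^2/\chi=2D_0/\lambda$.

Now place an impurity of radius $\delta$ at an interior point $z$ of the table and at its lattice translates. We describe an oriented line by its direction $v=(\cos\theta,\sin\theta)$ and its impact parameter $b=(q-z)\times v$. The lines that meet the impurity form the set $\Y=\{(\theta,b):|b|<\delta\}$. The impurity sends an incoming line $y\in\Y$ to an outgoing line $Ry$. We consider two types.
\begin{itemize}
\item[(HD)] A \emph{hard disk}. Here $R(\theta,b)=(\theta-2\arccos(b/\delta),b)$.
\item[(CP)] The \emph{truncated Coulomb potential} $\min\{0,1-\delta/|q-z|\}$. Inside it the particle follows a Kepler ellipse with major semi-axis $\delta$ from one end of the minor axis to the other, in a time less than $2\pi\delta$. Hence $R(\theta,b)=(\theta+\pi,b)$: the line is reflected in the point $z$. In optics this is known as the Eaton lens \cite{Eaton}.
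\end{itemize}

A free flight cannot join two copies of $z$, because by periodicity the whole line would then be free. So for small $\delta$ the particle meets at most one impurity between two collisions with the original scatterers. Let $T=T_\delta:M\to M$ be the map from one such collision to the next, with label increment $\psi_T$ and travel time $\tau_T$. It is reversible and preserves $m$. It agrees with $F$ outside the set $H\subset M$ of flights that meet an impurity. We identify $(H,m)$ with $(\Y,d\theta\,db)$, so that $m(H)=4\pi\delta$. The perturbed diffusion coefficient is given by the Green--Kubo formula
\begin{equation}\label{eq:Ddelta}
  D_\delta=\frac1{2\int\tau_T\,dm}\sum_{n\in\mathbb Z}\int\psi_T\cdot\psi_T\circ T^n\,dm,
  \qquad \int\tau_T\,dm=2\pi|Q|+O(\delta^2).
\end{equation}
For (HD) this is the usual diffusion coefficient of the enlarged billiard. For (CP) we take it as the definition; the series converges by Proposition~\ref{prop:mixing}.

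Call $z$ a \emph{centre of symmetry} if $q\mapsto2z-q$ preserves the family of scatterers. Put
\[
  L=\log\frac1\delta,\qquad c_*=\frac{4D_0}{\lambda|Q|}.
\]
For every Lorentz gas as above there is a set $\mathcal E\subset Q$ of Hausdorff dimension at most one such that the following two theorems hold as $\delta\to0$.

\begin{theorem}\label{thm:HD}
Let the impurity be a hard disk.
\begin{enumerate}[a)]
\item If $z$ is a centre of symmetry, then $D_\delta-D_0=-(c_*+o(1))\,\delta L$.
\item For every $z$ we have $|D_\delta-D_0|\le(c_*+o(1))\,\delta L$.
\item If $z\notin\mathcal E$, then $(D_\delta-D_0)/\delta$ has a finite limit, given by \eqref{eq:linear}.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:CP}
Let the impurity be the truncated Coulomb potential.
\begin{enumerate}[a)]
\item If $z\notin\mathcal E$, then $D_\delta-D_0=-(c_*+o(1))\,\delta L$.
\item If $z$ is a centre of symmetry, then $D_\delta-D_0=-(2c_*+o(1))\,\delta L$.
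\item For every $z$, all limit points of $(D_\delta-D_0)/(\delta L)$ lie in $[-2c_*,0]$.
\end{enumerate}
\end{theorem}

Theorem~\ref{thm:HD}a) applies to every finite horizon Lorentz gas with one disk per cell, with $z$ midway between two nearest neighbours. This includes the triangular gas of \cite{KDe}. Since $e$ is arbitrary, the factor in \eqref{eq:law} multiplies the whole diffusion matrix.

\begin{remark}\rm
The constant has a heuristic explanation. The particle meets an impurity at rate $2\delta/|Q|$. After meeting (CP) it retraces its path for a time $L/\lambda$, so a time $2L/\lambda$ is lost for diffusion. A hard disk at a centre of symmetry acts differently. It destroys orbits that would have passed close to $z$, and on these orbits the displacements before and after the passage agree for a time $L/\lambda$.
\end{remark}

\subsection{Standard families}

From now on $C,c>0$ and $\gamma\in(0,1)$ denote constants that may change from line to line but do not depend on $\delta$. We fix $\tau_0>0$ smaller than half the distance between any two scatterers, and smaller than half their distance from $z$. Put $\Lambda=1+2\tau_0\min\kappa$.

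An \emph{unstable curve} is a graph $\ph=\ph(r)$ with bounded curvature and with slope between two fixed positive constants. The \emph{homogeneity strips} are cut out of $M$ by the lines $|\ph|=\frac\pi2-k^{-2}$, $k\ge k_0$. A \emph{standard pair} $\ell$ is an unstable curve $W$ inside one strip, together with a probability density whose logarithm is $\frac13$-H\"older with a fixed constant. A \emph{standard family} is a finite measure with a given representation $\nu=\int\ell_\alpha\,d\pi(\alpha)$. We write $|\nu|$ for its mass and
\[
  Z(\nu)=\int|W_\alpha|^{-1}\,d\pi(\alpha).
\]
Then $|\nu|\le CZ(\nu)$, and $\mu$ is a standard family with $Z(\mu)<\infty$.

We use the following known facts \cite[Chapters 4, 5 and 7]{CM}. Lengths are measured in the adapted metric $\kappa|dr|+|d\ph|$, which is equivalent to the Euclidean one. A \emph{step} is a free flight of length between $\tau_0$ and a fixed upper bound, followed by a reflection at a scatterer. Only these bounds and the shapes of the scatterers enter (S1) and (S2), so different steps may use different congruent configurations; compare \cite{SYZ}.
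\begin{itemize}
\item[(S1)] A step maps a standard pair on $W$ to a combination of standard pairs. They are carried by the components $V$ into which tangencies and strip boundaries cut the image, and $|V|\le C|W|^{1/2}$. The minimal expansions $J_V\ge\Lambda$ satisfy $\sum_VJ_V^{-1}\le C$. The components in $\{\cos\ph<c\}$ contribute at most $C\sqrt c$ to this sum. If $W$ is short enough, then $\sum_VJ_V^{-1}\le\vartheta$ for a constant $\vartheta<1$. Distortion on components is bounded uniformly in the number of steps.
\item[(S2)] Let a beam of rays $(\theta,b(\theta))$ with $\|b\|_{C^2}=O(\delta)$ leave the impurity. Let it carry a density $\varrho(\theta)$ whose logarithm is $\frac13$-H\"older with constant at most $1$. At the first collision it becomes a standard family with $Z\le C\sup\varrho$. This is one step applied to a front issued from near $z$.
\item[(S3)] For Lipschitz functions $f$ on $M$ \cite[Theorem 7.31]{CM},
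\[
  \big|\nu(f\circ F^n)-|\nu|\,\mu(f)\big|\le C\gamma^nZ(\nu)\,(\|f\|_\infty+\Lip f).
\]
The cited theorem concerns probability families with bounded $Z$. The form above follows by applying it to the normalization of $\mu+\nu/Z(\nu)$.
\end{itemize}
By bounded distortion, a component $V$ contributes at most $C/(|W|J_V)$ to the $Z$-value of the image of a pair on $W$, after any number of steps. We add three elementary observations.
\begin{itemize}
\item[(R1)] Suppose $\phi\ge0$ has supremum and variation at most $K$ on each curve of $\nu$. Then $\phi\nu=\int_0^\infty1_{\{\phi>t\}}\nu\,dt$ is a standard family with $Z\le CKZ(\nu)$.
\item[(R2)] Along an unstable curve whose rays approach an impurity at distance $t$, the coordinates $\theta$ and $b$ are $C^2$ functions of $r$ with bounded derivatives, and $|db/dr|=\cos\ph+t(\kappa+\ph')\ge c$. So $H$ meets the curve in a bounded number of intervals of length $O(\delta)$, and $\nu(H)\le C\delta Z(\nu)$.
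\item[(R3)] Let $\Sing$ consist of $\partial M$ and of the points whose path to the next collision in $M$ is somewhere tangent to a scatterer or to an impurity. Apart from $\partial M$ it is made of converging fronts, so it lies in a bounded number of decreasing arcs. Hence $\nu\{\dist(\cdot,\Sing)<\eps\}\le C\eps Z(\nu)$. If the strip boundaries are added to $\Sing$, the same holds with $\eps^{2/3}$ in place of $\eps$.
\end{itemize}

\section{Checking uniform mixing}\label{sec:mixing}

The maps $T_\delta$ do not form a family with uniform geometry. The curvature of a hard disk is unbounded, and (CP) cuts curves without adding expansion. Small hard disks also appear in \cite{CD}. We give a short direct argument that covers both cases, in the spirit of the finite Markov approximations of \cite{BSC}.

The \emph{itinerary} of an orbit lists the scatterers and impurities it meets, up to a common lattice translation. Everything in this section also holds for $F$ in place of $T$, with the impurity ignored.

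\subsection{Growth of curves}

\begin{lemma}\label{lem:growth}
For small $\delta$, $T^n_*\nu$ is a standard family. The last $n$ steps of the itinerary are constant on each of its curves, and
\begin{equation}\label{eq:growth}
  Z(T^n_*\nu)\le C\big(\gamma^nZ(\nu)+|\nu|\big).
\end{equation}
For a hard disk, moreover,
\begin{equation}\label{eq:diskZ}
  Z\big(T_*(\nu|_H)\big)\le C\delta Z(\nu).
\end{equation}
\end{lemma}

\begin{proof}
Outside $H$, the map $T$ is a step. For (CP) it is also a step on $H$, since we may continue the flight straight through the impurity into the configuration reflected in $z$. We call this the reflected step.

For (HD), consider an interval of $W\cap H$. By (R2), $\theta=\Theta(b)$ on it, with $\|\Theta\|_{C^2}\le C$. Put $b=\delta\cos(t/2)$. The outgoing direction is $\theta'=\Theta(b)-t$. So $d\theta'/dt=-1+O(\delta)$, and $b$ has $C^2$ norm $O(\delta)$ as a function of $\theta'$. The density with respect to $\theta'$ is $\sin(t/2)$ times a function that is at most $C\delta/|W|$ and whose logarithm has H\"older constant $O(\delta^{1/3})$. Decompose $\sin(t/2)$ into indicators as in (R1) and apply (S2). This proves \eqref{eq:diskZ}. In both cases we obtain $Z(T_*\nu)\le CZ(\nu)$.

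It now suffices to find $p$ and $\eps_1$ such that
\begin{equation}\label{eq:half}
  Z(T^p_*\ell)\le\tfrac12Z(\ell)\qquad\text{if $|W|<\eps_1$ and $\delta$ is small.}
\end{equation}
Indeed, longer pairs satisfy $Z(T^p_*\ell)\le C^p/\eps_1$, and \eqref{eq:growth} follows by iteration.

Let $\{\cos\ph=c_1\}$ be a strip boundary. The orbits that hit a hard disk or enter $\{\cos\ph<c_1\}$ during the $p$ steps contribute at most $C^p(\delta+\sqrt{c_1})Z(\ell)$. To each remaining orbit we associate its \emph{pattern}, the set of steps at which it meets an impurity. For (HD) the pattern is empty.

Fix a pattern and move $W$ accordingly, regardless of the impact parameters. That is, apply $F$ at the steps outside the pattern. At the other steps, drop the pieces that miss $H$ and apply the reflected step to all rays of the remaining pieces. This is well defined because a short curve can send rays to only one copy of the impurity. All curves are short if $\eps_1$ is small, so the final components satisfy $\sum J_V^{-1}\le\vartheta^p$. By (R2), the orbits that really have this pattern occupy at most $Cp$ intervals on each component. They therefore contribute at most $Cp\,\vartheta^pZ(\ell)$.

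We claim that, for $\eps_1$ and $\delta$ small, a nonempty pattern occurring on $W$ is determined by its first and last element. Suppose this fails along a sequence $\eps_1,\delta\to0$. Take two orbits whose patterns differ but have the same first and last element. Their collisions are uniformly non-grazing, so they stay $o(1)$-close up to the first step where the patterns differ. At that step one of them narrowly misses the impurity, although it meets an impurity both earlier and later. We thus obtain an unperturbed orbit segment that passes three copies of $z$ with impact parameters
\[
  |b_1|<\delta,\qquad\delta\le|b_2|=o(1),\qquad|b_3|<\delta .
\]
A subsequence converges to an orbit through three copies of $z$, with non-grazing collisions between the passages. Ignore any scatterers that the limit orbit merely touches. Then $b_1,b_2,b_3$ are $C^1$ functions of the initial line near the limit, and they vanish at the limit. Their differentials are, up to sign, the values of a transversal Jacobi field at the three passages. At the middle passage such a field is non-contracting in at least one time direction, and in that direction it grows at least by the factor $\Lambda$ until the next passage. There are no conjugate points, so $(b_1,b_3)$ are local coordinates. Hence
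\[
  |b_2|\le(\Lambda^{-1}+o(1))\max\{|b_1|,|b_3|\}<\delta,
\]
a contradiction.

So at most $(p+1)^2$ patterns occur, and
\[
  Z(T^p_*\ell)\le\big(Cp^3\vartheta^p+C^p(\delta+\sqrt{c_1})\big)Z(\ell).
\]
Choosing first $p$, then $c_1$, and then $\eps_1$ and $\delta$ gives \eqref{eq:half}.
\end{proof}

\subsection{Decay of correlations}

Consider the set of points that have the same itinerary as $x$ for $n$ steps and the same $n$-th collision point. Let $\Gamma_n(x)$ be its connected component containing $x$. This is a converging front, hence a decreasing curve. Let $w_i=\cos\ph_i|dr_i|$ be its infinitesimal width at the $i$-th collision, counting collisions with hard disks too. The mirror equation gives
\[
  w_{i-1}\ge w_i+2\tau_0\kappa_i|dr_i|,\qquad|d\ph_i|\le\kappa_i|dr_i|+w_{i-1}/\tau_0 .
\]
Therefore, uniformly in $\delta$,
\begin{equation}\label{eq:contract}
  \kappa_i|dr_i|+|d\ph_i|\le C\Lambda^{-i}|dr_0|.
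\end{equation}
For a bounded function $g$ put
\[
  \omega(g)=\inf_n\,\sup\{|g(x)-g(x')|:\ x\in M,\ x'\in\Gamma_n(x)\}.
\]
Then $\omega(g)=0$ if $g$ depends on a finite part of the forward itinerary. Also $\omega(f\circ T^k)\le C\Lambda^{-k}\Lip f$.

Let $P_\eps g(x)$ be the Lebesgue average of $g$ over the square of side $\eps$ centred at $x$, multiplied by a cutoff. The cutoff vanishes within distance $2\eps$ of $\partial M$, equals $1$ beyond distance $3\eps$, and is linear in between. Thus $\Lip P_\eps g\le C\|g\|_\infty/\eps$.

\begin{lemma}\label{lem:smooth}
For small $\eps$ and every standard family $\nu$,
\[
  |\nu(g)-\nu(P_\eps g)|\le CZ(\nu)\big(\eps^{1/3}\|g\|_\infty+\omega(g)\big).
\]
\end{lemma}

\begin{proof}
This is the classical absolute continuity argument, with attention to the constants. By (R3) the cutoff is harmless. So it suffices to compare a standard pair $\ell$ on $W$ with its translate $\ell'$ on $W'=W+u$, where $|u|\le\eps$. Extend $g$ by zero outside $M$ and fix $n$.

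Call $x\in W$ good if it is at distance at least $\sqrt\eps$ from the ends of $W$ and
\[
  \dist(T^ix,\Sing)\ge\sqrt\eps\,\Lambda^{-i/2}\qquad\text{for all }i\ge0 .
\]
By (R3) and Lemma~\ref{lem:growth}, the other points have $\ell$-measure at most $C\sqrt\eps/|W|$.

Let $x$ be good. The curve $\Gamma_n(x)$ can end only at a point with an iterate in $\Sing$. By \eqref{eq:contract} it therefore extends a distance $c\sqrt\eps$ on both sides of $x$. It is decreasing, so it meets $W'$ at a point $h(x)$ with $|h(x)-x|\le C\eps$. The map $h$ is injective, because such a decreasing curve meets $W$ only once.

The orbits of $x$ and $h(x)$ have the same $n$-th collision point. So $h'$ is the quotient of the two values of
\[
  \left|\frac{dr_{\rm last}}{dr_0}\right|=\frac{\cos\ph_0}{\cos\ph_{\rm last}}\prod_i(1+\tau_iB_i),
\]
where the product runs over all flights. The curvatures $B_i$ of the outgoing fronts satisfy
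\[
  B_0=\frac{\kappa_0+\ph_W'}{\cos\ph_0},\qquad
  B_{i+1}=\frac{2\kappa_{i+1}}{\cos\ph_{i+1}}+\frac1{\tau_i+1/B_i}.
\]
At the collision $T^jx$ we have $\cos\ph\ge c\dist(T^jx,\Sing)$. The same bound holds at a collision with a hard disk during the following flight, since there $\cos\ph\ge1-|b|/\delta$. By \eqref{eq:contract}, the values of $\log\tau$, $\log\kappa$ and $\log\cos\ph$ on the two orbits thus differ by at most $C\sqrt\eps\,\Lambda^{-j/2}$ during the $j$-th application of $T$. The values of $\log B_0$ differ by at most $C\sqrt\eps$.

In logarithmic variables the recursion is $1$-Lipschitz in $\tau$, $\kappa$ and $\cos\ph$, and
\[
  0\le\frac{\partial\log B_{i+1}}{\partial\log B_i}\le\frac1{1+\tau_iB_i}\le\Lambda^{-1}.
\]
Summing the differences gives $|\log h'|\le C\sqrt\eps$. The densities at $x$ and $h(x)$ have ratio $1+O(\eps^{1/3})$. So $h$ couples $\ell$ and $\ell'$ along the curves $\Gamma_n$, up to a mass $C\eps^{1/3}/|W|$. Taking the infimum over $n$ and averaging over $u$ proves the lemma.
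\end{proof}

Apply Lemma~\ref{lem:smooth} for the unperturbed map to $F^n_*\nu$ and to $\mu$, and use (S3) with $\eps=\gamma^{n/2}$. For every function $g$ of a finite part of the forward $F$-itinerary we obtain
\begin{equation}\label{eq:equi}
  \big|\nu(g\circ F^n)-|\nu|\,\mu(g)\big|\le C\gamma^nZ(\nu)\|g\|_\infty .
\end{equation}
For $T$ a weaker rate will be enough.

\begin{prop}\label{prop:mixing}
For all small $\delta$ and all $n\ge0$,
\[
  \left|\int\psi_T\cdot\psi_T\circ T^n\,dm\right|\le Ce^{-c\sqrt n}.
\]
\end{prop}

\begin{proof}
The normalized Lebesgue measure on a square used in $P_\eps$ is a standard family with $Z\le C\eps^{-2}$. By Lemma~\ref{lem:growth} there are constants $C_0,C_1$ such that its image under $T^k$, $k=\lceil C_1\log(1/\eps)\rceil$, has $Z\le C_0$. We take $C_1$ so large that also $\Lambda^{-k}\le\eps^2$.

We first show that there is $n_0$ such that, for small $\delta$ and all bounded $g$,
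\begin{equation}\label{eq:finite}
  \big|\nu(g\circ T^{n_0})-|\nu|\,\mu(g)\big|\le Z(\nu)\Big(\frac{\|g\|_\infty}{2C_0}+C\omega(g)\Big).
\end{equation}
By Lemma~\ref{lem:smooth} we may replace $g$ by $P_{\eps_0}g$ in both terms. By (R2), $T^{n_0}_*\nu$ and $F^{n_0}_*\nu$ differ by at most $Cn_0\delta Z(\nu)$ in total variation. Applying (S3), we get \eqref{eq:finite} with $C(\eps_0^{1/3}+\gamma^{n_0}/\eps_0+n_0\delta)$ as the coefficient of $\|g\|_\infty$. Now choose $\eps_0$, then $n_0$, then $\delta$.

Let $\Delta(n)=\sup_\nu|\nu(\psi_T\circ T^n)|/Z(\nu)$, so that $\Delta(n)\le C$. Put $G=\psi_T\circ T^{n+k}$ and $f=P_\eps G$. Then
\[
  \|f\|_\infty\le C_0\Delta(n),\qquad\omega(f\circ T^k)\le C\eps .
\]
Since $\omega(G)=0$ and $\mu(G)=0$, Lemma~\ref{lem:smooth} gives $|\mu(f)|\le C\eps^{1/3}$ and
\[
  \nu(G\circ T^{k+n_0})=\nu(f\circ T^{k+n_0})+O(\eps^{1/3}Z(\nu)).
\]
Applying \eqref{eq:finite} to $g=f\circ T^k$ we conclude that
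\[
  \Delta(n+2k+n_0)\le\tfrac12\Delta(n)+C\eps^{1/3}.
\]
Hence $\Delta(n)\le C2^{-n/(2k+n_0)}+C\eps^{1/3}$. The choice $\eps=e^{-\sqrt n}$ yields $\Delta(n)\le Ce^{-c\sqrt n}$. Finally, $\psi_T\circ T^{-1}$ is bounded and constant on each curve of the standard family $T_*m=m$. The claim follows.
\end{proof}

\section{Transport coefficients}\label{sec:transport}

Let $U$ be a ball that contains the impurity and whose closure lies in the interior of the table. Let $c_0$ be the $e$-coordinate of its centre. An oriented line $y$ meeting $U$ determines an \emph{unperturbed} orbit. Denote by $c_{-1},c_{-2},\dots$ the labels of the scatterers it hits before crossing $U$, and by $c_1,c_2,\dots$ those it hits afterwards. For $j,k\ge1$ put
\[
  \psi^-_j=c_{1-j}-c_{-j},\qquad\psi^+_k=c_k-c_{k-1},\qquad S^\pm_n=\sum_{k=1}^n\psi^\pm_k .
\]
Let $\Prob$ be the uniform distribution on $\Y$ and $\Ex$ its expectation. For $R$ equal to one of the two scattering maps or to the identity, define
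\[
  C_{jk}(R)=\Ex\big[\psi^-_j\cdot\psi^+_k\circ R\big],\qquad\Sigma(R)=\sum_{j,k\ge1}C_{jk}(R).
\]
Time reversal $\iota(\theta,b)=(\theta+\pi,-b)$ satisfies $\psi^-_j=-\psi^+_j\circ\iota$ and $\iota R\iota=R^{-1}$. Both $\iota$ and $R$ preserve $\Prob$. It follows that $C_{jk}(R)=C_{kj}(R)$.

\subsection{A first order formula}

Write $x(y)\in M$ for the first collision of the ray $y$, so that $\psi^+_k=\psi\circ F^{k-2}\circ x$ for $k\ge2$. We use two representations of the law of $x(Ry)$ as a standard family.

In the first, we decompose $\Prob$ into the beams $b=\text{const}$. By (S2) this gives $Z\le C$.

The second is \emph{adapted to the past}. Given $j$, represent $m$ as $F^j_*m$, restrict it to $H$, apply $T$ (or $F$ if $R=\id$), and divide by $4\pi\delta$. Then $\psi^-_1,\dots,\psi^-_j$ are constant on each curve. By (R1), (R2) and Lemma~\ref{lem:growth} we have $Z\le C/\delta$, uniformly in $j$. For a hard disk \eqref{eq:diskZ} even gives $Z\le C$.

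\begin{lemma}\label{lem:moments}
\begin{enumerate}[a)]
\item For $0\le p<q$,
\[
  \Ex(S^\pm_q-S^\pm_p)^2=\sigma^2(q-p)+O(1),\qquad\Ex(S^\pm_q-S^\pm_p)^4\le C(q-p)^2 .
\]
\item $|C_{jk}(R)|\le C\delta^{-1}\gamma^{\max(j,k)}$. For a hard disk, $|C_{jk}(R)|\le C\gamma^{\max(j,k)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
a) By time reversal it suffices to treat $S^+$. Use the first representation. By \eqref{eq:equi}, the expectation of a bounded function of $\psi^+_j,\psi^+_{j+1},\dots,\psi^+_l$ is within $C\gamma^j$ of its stationary value. By Lemma~\ref{lem:growth} and \eqref{eq:equi}, its covariance with a bounded function of $\psi^+_1,\dots,\psi^+_i$ is $O(\gamma^{j-i})$. Hence, for $i\le j\le k\le l$,
\begin{align*}
  \big|\Ex[\psi^+_i\psi^+_j]-\mu(\psi\cdot\psi\circ F^{j-i})\big|&\le C\gamma^{\max(i,\,j-i)},\\
  \big|\Ex[\psi^+_i\psi^+_j\psi^+_k\psi^+_l]\big|&\le C\min\{\gamma^{l-k},\,\gamma^{j-i}+\gamma^i\}.
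\end{align*}
Summation gives both claims.

b) By symmetry we may assume $k\ge j$. Apply \eqref{eq:equi} to each curve of the representation adapted to the past.
\end{proof}

\begin{prop}\label{prop:response}
For both impurities and every $z$,
\begin{equation}\label{eq:response}
  D_\delta-D_0=\frac{2\delta}{|Q|}\big(\Sigma(R)-\Sigma(\id)\big)+O(\delta^2L^9).
\end{equation}
\end{prop}

\begin{proof}
Put $N=\lceil L^3\rceil$. By Proposition~\ref{prop:mixing}, the series in \eqref{eq:D0} and \eqref{eq:Ddelta} are bounded, and their terms with $|n|>N$ add up to $O(\delta^2)$. So, up to $O(\delta^2)$, the number $4\pi|Q|(D_\delta-D_0)$ is the difference between
\[
  \int\psi_T\sum_{|n|\le N}\psi_T\circ T^n\,dm
\]
and the same expression for $F$. Orbits that do not meet an impurity during these $2N+1$ steps are the same for both maps, and their contributions cancel.

An orbit that leaves the impurity with distribution $\Prob$ meets an impurity again at a given step with probability $O(\delta)$. This follows from (S2), Lemma~\ref{lem:growth} and (R2). It holds for both maps and, by reversibility, in both time directions. The orbits with more than one encounter therefore have measure $O(N^2\delta^2)$. With an error of the same measure, we may let the line of a single encounter range over all of $\Y$ and continue its orbit by the unperturbed dynamics. The integrand is $O(N)$. So, up to $O(N^3\delta^2)$, the remaining contribution for $T$ is
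\[
  4\pi\delta\;\Ex\sum_{|s|\le N}\ \sum_{|s'-s|\le N}\xi_s\xi_{s'},
\]
where
\[
  \xi_{-j}=\psi^-_{j+1},\qquad\xi_0=\psi^-_1+\psi^+_1\circ R,\qquad\xi_k=\psi^+_{k+1}\circ R\qquad(j,k\ge1).
\]
For $F$ we get the same expression with $R=\id$.

Products of two past increments cancel in the difference. So do products of two future increments, because $R$ preserves $\Prob$. What remains is
\[
  8\pi\delta\sum_{j+k\le N+2}\big(C_{jk}(R)-C_{jk}(\id)\big).
\]
By Lemma~\ref{lem:moments}b) the restriction on $j+k$ can be removed at a cost $O(\delta^2)$.
\end{proof}

We call $\Sigma(R)$ the \emph{gain} term and $\Sigma(\id)$ the \emph{loss} term. They describe the orbits that the impurity creates and those that it removes.

\subsection{A closer look at the logarithmic time scale}

We now show that past and future can be correlated only during the first $L/\chi$ collisions, and that the two sides of the impurity share their future for that long.

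\begin{lemma}\label{lem:lyap}
Let $J_n=\|DF^n\|$. The expansion of $F^n$ along any unstable curve is comparable to $J_n$. Moreover $n^{-1}\log J_n\to\chi$ in probability, uniformly over standard probability families with bounded $Z$.
\end{lemma}

\begin{proof}
All entries of $DF^n$ have the same sign \cite[(2.26)]{CM}, and the two components of an unstable vector are comparable and of equal sign. This gives the first claim. It also shows that $\log J_n$ is additive over blocks of length $k$, with an error $O(1)$ per block.

The function $f_k=|k^{-1}\log J_k-\chi|$ is continuous $\mu$-almost everywhere. It is bounded by $C+k^{-1}\sum_{i=1}^k\log(1/\cos\ph_i)$. By (R3) and Lemma~\ref{lem:growth} it is therefore uniformly integrable under the measures $F^i_*\nu$. So (S3) gives $\nu(f_k\circ F^i)\to\mu(f_k)$ as $i\to\infty$, uniformly in $\nu$. Hence
\[
  \limsup_{n\to\infty}\ \sup_\nu\ \nu\big(|n^{-1}\log J_n-\chi|\big)\le\mu(f_k)+C/k .
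\]
The right side tends to zero as $k\to\infty$, by the subadditive ergodic theorem.
\end{proof}

\begin{prop}\label{prop:ehrenfest}
Let $n=\lfloor L/\chi\rfloor$. For every $z$ the following hold.
\begin{enumerate}[a)]
\item $\Ex\big(S^+_n(\theta,b)-S^+_n(\theta,-b)\big)^2=o(L)$.
\item If $R$ is the identity or the map (CP), then $\Sigma(R)=\Ex[S^-_n\cdot S^+_n\circ R]+o(L)$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix $\eta\in(0,\frac12)$ and put $n_\pm=\lfloor(1\pm\eta)n\rfloor$. Let $\Sing'$ be the singular set of $F$ together with the strip boundaries. Call $y\in\Y$ \emph{regular} if
\begin{enumerate}[(i)]
\item its line is at distance at least $L^{-3}$ from the parallel tangents of all scatterers within reach of one flight;
\item $\dist(F^ix(y),\Sing')\ge L^{-3}$ for $0\le i\le n_+$;
\item $J_{n_-}(x(y))\le\delta^{-1+\eta/2}$ and $J_{n_+}(x(y))\ge\delta^{-1-\eta/2}$.
\end{enumerate}
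Condition (i) fails with probability $O(L^{-3})$. By (R3) and Lemma~\ref{lem:growth}, condition (ii) fails with probability $O(L^{-1})$. By Lemma~\ref{lem:lyap}, condition (iii) fails with probability $o(1)$.

Let $y$ be regular, let $W$ be an unstable curve through $x(y)$, and let $k\le n_+$. Consider the component of $F^kW$ that contains $F^kx(y)$. By (ii) and expansion:
\begin{quote}
$(*)$\quad each end of this component is either the image of an end of $W$, or at distance at least $cL^{-3}$ from $F^kx(y)$.
\end{quote}

a) Let $y=(\theta,b)$ be regular. By (i), the parallel beam between $(\theta,b)$ and $(\theta,-b)$ lands on a single scatterer, as an unstable curve $W$ of length at most $CL^{3/2}\delta$. By (iii) and bounded distortion, its component at time $n_-$ has length at most $CL^{3/2}\delta^{\eta/2}=o(L^{-3})$. By $(*)$ the curve has not been cut. So $S^+_{n_-}(\theta,b)=S^+_{n_-}(\theta,-b)$ for regular $y$. By Lemma~\ref{lem:moments}a), the $L^2$ norm in a) is at most
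\[
  2\|S^+_n-S^+_{n_-}\|_2+2\|S^+_{n_-}\|_4\,\Prob(\text{not regular})^{1/4}
  \le\big(C\sqrt\eta+o(1)\big)\sqrt L .
\]
Since $\eta$ is arbitrary, a) follows.

b) By Lemma~\ref{lem:moments}b) there is a constant $A>2/\chi$ such that, with $n''=\lceil AL\rceil$,
\[
  \Sigma(R)=\Ex[S^-_{n''}\cdot S^+_{n''}\circ R]+o(1).
\]
Put $n'=\lfloor(1+2\eta)n\rfloor$ and $Y=(S^+_{n''}-S^+_{n'})\circ R$. We claim that
\begin{equation}\label{eq:late}
  \Ex[S^-_p\,Y]=o(L)\qquad\text{uniformly for }p\le n''.
\end{equation}

Use the representation adapted to the past, with $j=n''$. It has $Z\le C/\delta$. So, except with probability $C\delta^{\eta/4}$, the point $x(Ry)$ is at distance at least $\delta^{1+\eta/4}$ from the ends of its curve. Suppose that this is the case and that $Ry$ is regular. Then the component at time $n_+$ cannot reach the image of an end, since by (iii) it would have length at least $c\delta^{-\eta/4}$. By $(*)$ its length is at least $cL^{-3}$.

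Let $\Omega$ be the event that the component at time $n_+$ has length at least $cL^{-3}$. We have shown $\Prob(\Omega^c)=o(1)$. The sum $S^-_p=O(L)$ is constant on each component, and the components in $\Omega$ form a family with $Z\le CL^3$. So \eqref{eq:equi} gives
\[
  |\Ex[S^-_pY1_\Omega]|\le CL^4\gamma^{n'-n_+}=o(1).
\]
On the complement, Lemma~\ref{lem:moments}a) gives
\[
  |\Ex[S^-_pY1_{\Omega^c}]|\le\|S^-_p\|_4\|Y\|_4\,\Prob(\Omega^c)^{1/2}=o(L).
\]
This proves \eqref{eq:late}.

Using \eqref{eq:late} with $p=n''$ and $p=n'$, together with $C_{jk}=C_{kj}$, we obtain $\Sigma(R)=\Ex[S^-_{n'}\cdot S^+_{n'}\circ R]+o(L)$. By Cauchy--Schwarz and Lemma~\ref{lem:moments}a), replacing $n'$ by $n$ costs at most $(C\sqrt\eta+o(1))L$. Since $\eta$ is arbitrary, b) follows.
\end{proof}

\subsection{Typical positions of the impurity}

For $w\in U$ let $(w,\theta)$ denote the line through $w$ with direction $\theta$. Define
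\begin{align*}
  \Phi_{jk}(w)&=\frac1{2\pi}\int_0^{2\pi}\psi^-_j(w,\theta)\,\psi^+_k(w,\theta)\,d\theta,\\
  \Psi_{jk}(w)&=\frac1{8\pi}\int_0^{2\pi}\!\!\int_0^{2\pi}\psi^-_j(w,\theta)\,\psi^+_k(w,\theta')\,
  \Big|\sin\frac{\theta-\theta'}2\Big|\,d\theta\,d\theta' .
\end{align*}

\begin{prop}\label{prop:typical}
\begin{enumerate}[a)]
\item For a hard disk and every $z\in U$, the series $\Psi(z)=\sum_{j,k}\Psi_{jk}(z)$ converges absolutely, and $\Sigma(R)\to\Psi(z)$ as $\delta\to0$.
\item The series $\Phi=\sum_{j,k}\Phi_{jk}$ converges in the Sobolev space $H^s_{\rm loc}(U)$ for every $s<\frac12$. For all $z\in U$ outside a set of Hausdorff dimension at most one, $\Sigma(\id)$ converges as $\delta\to0$ to the Lebesgue value $\Phi(z)$.
\end{enumerate}
\end{prop}

\begin{proof}
a) Under $\Prob$ the deflection angle $t\in(0,2\pi)$ has density $\frac14\sin(t/2)$ and is independent of $\theta$. Only finitely many rays from $z$ have a tangency within a given number of flights. So $C_{jk}(R)\to\Psi_{jk}(z)$ by bounded convergence. Lemma~\ref{lem:moments}b) provides a summable bound that is uniform in $\delta$. As in \cite{Can}, the reason for convergence is that the perturbation emits long unstable curves.

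b) Let $\zeta\in C^\infty_c(U)$, and let $Xf(y)$ be the integral of $f$ along the line $y$. Then
\begin{equation}\label{eq:dual}
  \int\zeta\,\Phi_{jk}\,f\,dw=\frac1{2\pi}\int\psi^-_j\psi^+_k\,X(\zeta f)\,d\theta\,db .
\end{equation}
The X-ray transform in the plane gains half a derivative: $\|X(\zeta f)\|_{L^2}\le C\|f\|_{H^{-1/2}}$ \cite[Theorem II.5.1]{Nat}. Hence $\|\zeta\Phi_{jk}\|_{H^{1/2}}\le C$.

On the other hand $\Phi_{jk}=\Phi_{kj}$, so let $k\ge j$. Regard \eqref{eq:dual} as an integral over the flights that cross a copy of $U$, and represent $m$ as $F^j_*m$. On each curve the weight $\psi^-_jX(\zeta f)$ has supremum and variation at most $C\|f\|_{C^1}$. By (R1) and \eqref{eq:equi}, the integral is $O(\gamma^k\|f\|_{C^1})$. Hence $\|\zeta\Phi_{jk}\|_{H^{-3}}\le C\gamma^{\max(j,k)}$. Interpolating between the two bounds, we get exponential decay in $H^s$ for each $s<\frac12$. So the series converges there, and in particular in $L^3_{\rm loc}(U)$.

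Now let $k_\delta(w)=\big(2\pi\delta\sqrt{\delta^2-|w|^2}\big)^{-1}$ for $|w|<\delta$, and $k_\delta(w)=0$ otherwise. Its integral along every line that meets this disk equals $1/(2\delta)$. Therefore $C_{jk}(\id)=(k_\delta*\Phi_{jk})(z)$. Since $k_\delta\in L^{3/2}$, we may sum and obtain
\begin{equation}\label{eq:conv}
  \Sigma(\id)=(k_\delta*\Phi)(z)\qquad\text{for every }z\in U\text{ and small }\delta .
\end{equation}
By H\"older's inequality and scaling, for any number $a$,
\[
  |\Sigma(\id)-a|\le C\Big(\delta^{-2}\int_{|w-z|<\delta}|\Phi(w)-a|^3\,dw\Big)^{1/3}.
\]
A function in $H^s(\mathbb R^2)$, $0<s<1$, has Lebesgue points in the $L^q$ sense for $q<2/(1-s)$ outside a set of zero $(s,2)$-capacity. Such a set has Hausdorff dimension at most $2-2s$ \cite[Sections 6.2 and 5.1]{AH}. Take $q=3$ and let $s\uparrow\frac12$.
\end{proof}

We define $\mathcal E$ as the union of the exceptional sets over a countable cover of the interior of $Q$ by balls $U$ and over three pairwise non-parallel vectors $e$. All quantities above are quadratic forms in $e$, so this set serves for every direction.

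\subsection{Proof of the theorems}

Let $n=\lfloor L/\chi\rfloor$ and $\Sigma_*=2D_0L/\lambda=\sigma^2L/\chi$. Note that $2\delta\Sigma_*/|Q|=c_*\delta L$. By Lemma~\ref{lem:moments}a) and Proposition~\ref{prop:ehrenfest}a),
\begin{equation}\label{eq:parallel}
  \Ex(S^\pm_n)^2=\Sigma_*+O(1),\qquad
  \Ex\big[S^+_n(\theta,b)\,S^+_n(\theta,-b)\big]=\Sigma_*+o(L).
\end{equation}
We evaluate the two terms in \eqref{eq:response}.
\begin{enumerate}[(1)]
\item \emph{Loss term, any $z$.} Proposition~\ref{prop:ehrenfest}b), Cauchy--Schwarz and \eqref{eq:parallel} give $|\Sigma(\id)|\le\Sigma_*+o(L)$.
\item \emph{Loss term, $z$ a centre of symmetry.} Centre $U$ at $z$. The symmetry gives $\psi^+_k(\theta+\pi,b)=-\psi^+_k(\theta,b)$. Combined with time reversal this yields $S^-_n(\theta,b)=S^+_n(\theta,-b)$. By Proposition~\ref{prop:ehrenfest}b) and \eqref{eq:parallel}, $\Sigma(\id)=\Sigma_*+o(L)$.
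\item \emph{Loss term, $z\notin\mathcal E$.} By Proposition~\ref{prop:typical}b), $\Sigma(\id)=\Phi(z)+o(1)$.
\item \emph{Gain term for (HD), any $z$.} By Proposition~\ref{prop:typical}a), $\Sigma(R)=\Psi(z)+o(1)$.
\item \emph{Gain term for (CP), any $z$.} Time reversal alone gives
\[
  S^-_n(\theta,b)\cdot S^+_n(R(\theta,b))=-S^+_n(\theta+\pi,-b)\,S^+_n(\theta+\pi,b).
\]
By Proposition~\ref{prop:ehrenfest}b) and \eqref{eq:parallel}, $\Sigma(R)=-\Sigma_*+o(L)$.
\end{enumerate}
Insert these into \eqref{eq:response}. Parts a), b) and c) of Theorem~\ref{thm:HD} follow from (4) combined with (2), (1) and (3) respectively. In part c) the limit is
\begin{equation}\label{eq:linear}
  \lim_{\delta\to0}\frac{D_\delta-D_0}\delta=\frac2{|Q|}\big(\Psi(z)-\Phi(z)\big).
\end{equation}
Parts a), b) and c) of Theorem~\ref{thm:CP} follow from (5) combined with (3), (2) and (1) respectively.\hfill q.e.d.

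\section{Conclusions and outlook}

\begin{enumerate}[(1)]
\item Logarithmic corrections of the kind found in \cite{KHK} occur in Hamiltonian particle systems. They occur in the periodic Lorentz gas of hard disks, and they can be produced in every finite horizon Lorentz gas by a Coulomb impurity. For hard disks both the modulus $\delta\log(1/\delta)$ and the constant $c_*$ are optimal. The constant involves only the diffusion coefficient, the free area and the Lyapunov exponent. In particular, \eqref{eq:law} determines $\lambda$ from transport data.

\item A change of the symbolic dynamics is not what decides whether a logarithm appears. A hard disk creates new itineraries wherever it is placed, yet for $z\notin\mathcal E$ the response is linear. In both of our examples the logarithm comes from a reversing symmetry, which ties the future of the affected orbits to their past.

\item Our results concern the limit of vanishing impurity size. They do not decide whether the log-Lipschitz bound of \cite{CD} is attained within a family of tables of bounded curvature. We also leave two questions about hard disks open. The first is whether centres of symmetry are the only positions where linear response fails. The second concerns the loss function $\Phi$. By \eqref{eq:conv} it is unbounded near every centre of symmetry. We expect, but have not proved, that its Sobolev exponent is exactly $\frac12$ on every open set, so that the linear response is itself a fractal function of the position of the impurity.
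\end{enumerate}

\end{document}
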